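# The number of orders in a number field of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an asymptotic formula, with a power-saving error term, for the number of orders of index at most $X$ in any number field of degree $n\ge 6$. The same formula counts subrings of $\mathbb Z^n$. The growth exponent was previously known only for $n\le5$. We also determine the abscissa of convergence of every local factor of the order zeta function. The proof reduces the count to one log canonical threshold, which we compute using $S_n$-symmetry.

## 1. Introduction

Let $K$ be an étale $\mathbb Q$-algebra of degree $n$, for example a number field or $\mathbb Q^n$. Write $\mathcal O_K$ for its maximal order and $\Delta_K$ for its discriminant. Let $f_K(k)$ be the number of orders (unital subrings) of index $k$ in $\mathcal O_K$, and put
$$\mathcal N_K(X)=\sum_{k\le X}f_K(k),\qquad Z_K(s)=\sum_{k\geq 1} f_K(k)k^{-s}=\prod_pZ_{K,p}(s).$$
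Kirschmer and Klüners [KK] give an algorithm that lists these orders. We determine how many there are and what a typical one looks like.

### Previous results

The series $Z_K$ was computed by Datskovsky and Wright [DW] for $n=3$. For $n=4$, almost all its factors were computed by Nakagawa [Na]; see also Liu [Li]. By du Sautoy and Grunewald [dSG], $\mathcal N_K(X)\sim CX^a(\log X)^{b}$ for some $a$ and $b$, which their method does not identify. Sulca showed that for number fields $a$ depends only on $n$ (see [BS, §1]).

Let $r_2$ be the number of Galois orbits of two-element subsets of $\operatorname{Hom}(K,\overline{\mathbb Q})$. For number fields and for $\mathbb Q^n$, Kaplan, Marcinek and Takloo-Bighash [KMT] proved
$$\mathcal N_K(X)\sim C_KX(\log X)^{r_2-1}\quad(n\le5),\qquad \mathcal N_K(X)\ll X^{n/2-7/6+\varepsilon}\quad(n\ge6).$$
The latter is still the upper bound recorded in the 2026 paper [BS].

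The best lower bounds come from Brakenhoff's observation [Br] that every lattice between $\mathbb Z+k^2\mathcal O_K$ and $\mathbb Z+k\mathcal O_K$ is an order; see also [AKKM, Is]. These orders show that the local and global abscissae of convergence are at least
$$c_n=\max_{0\le d\le n-1}\frac{d(n-1-d)}{n-1+d}\qquad\text{and}\qquad \sigma_n=\max_{0\le d\le n-1}\frac{d(n-1-d)+1}{n-1+d},$$
respectively. Both numbers are asymptotic to $(3-2\sqrt2)n\approx0.17n$.

### New results

We show that these lower bounds give the true exponents. Throughout, $n\ge3$ and
$$m=n-1,\qquad D=\text{the integer nearest to }m\sqrt2,\qquad \beta=D-m,\qquad\alpha=m-\beta .$$
By Lemma 1 below, $c_n=\alpha\beta/D$ and $\sigma_n=(\alpha\beta+1)/D$. We usually write $c$ and $\sigma$.

**Theorem A.** *Let $K$ be an étale $\mathbb Q$-algebra of degree $n$.*

1. *If $n\ge7$, then*
$$\mathcal N_K(X)=C_KX^{\sigma_n}+O_{K,\varepsilon}\big(X^{\sigma_n-\frac1{D(D+1)}+\varepsilon}\big),\qquad C_K=\frac1{\alpha\beta+1}\prod_p\Big(1-\frac1p\Big)Z_{K,p}(\sigma_n)>0 .$$
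2. *If $n=6$, then $\mathcal N_K(X)=XP_K(\log X)+O_K(X^{1-\eta})$ for some $\eta>0$, where $P_K$ is a polynomial of degree exactly $r_2$.*

| $n$ | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|
| upper bound for the exponent in [KMT] | 11/6 | 7/3 | 17/6 | 10/3 | 23/6 |
| true exponent | 1 | 9/8 | 13/10 | 16/11 | 21/13 |

For $n=6$ there is one more logarithm than the pattern for $n\le5$ suggests. For $n\ge7$ there is no logarithm, whatever the Galois group. Corollary 8 describes a typical order when $n\ge 7$.

**Theorem B.** *For every $n\ge3$ and every prime $p$, ramified or not, $Z_{K,p}(s)$ has abscissa of convergence exactly $c_n$. Moreover, uniformly in $K$,*
$$f_K(k)\ll_{n,\varepsilon}|\Delta_K|^{c_n/2}\,k^{c_n+\varepsilon}.$$

Both theorems follow from a geometric statement. Give $\mathbb C^n$ coordinatewise multiplication, and let $V=(\mathbb C^n/\mathbb C\cdot1)^\alpha$, a space of dimension $N=\alpha m$. Let $\mathfrak a\subset\mathbb C[V]$ be the ideal generated by the $n\times n$ determinants
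$$\det(1,r_1,\dots,r_\alpha,\;r_{i_1}r_{j_1},\dots,r_{i_\beta}r_{j_\beta}),\qquad (r_1,\dots,r_\alpha)\in V. \tag{1}$$
These do not depend on the lifts of the $r_i$ to $\mathbb C^n$. They are forms of degree $\alpha+2\beta=D$.

**Theorem C.** *The log canonical threshold of $\mathfrak a$ is $N/D$.*

The idea of the proof is as follows. If Theorem C failed, a connectedness argument would produce an $S_n$-invariant valuation witnessing the failure (§3). Invariance forces the $n$ coordinates into general position. Castelnuovo's argument then supplies enough independent equations to give a contradiction (§4). We pass to orders by choosing $\alpha$ random elements in each order (§§5–7).

## 2. Two numerical lemmas

Put
$$\theta=N/D,\qquad\kappa=\alpha-\beta+1-c,\qquad x^+=\max(x,0).$$

**Lemma 1.** *We have $c=\alpha\beta/D$, $\sigma=c+1/D$ and $\theta=\alpha-c$. Moreover*
$$1\le\beta\le\alpha\le2\beta,\qquad 2/D\le\kappa\le2,$$
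*and $\sigma_n$ is strictly increasing for $n\ge3$.*

*Proof.* The definition of $D$ gives $D(D-1)<2m^2\le D(D+1)$. By parity,
$$2\le 2m^2-D(D-1)\le2D. \tag{2}$$
With $e=m+d$, the expressions maximized in $c_n$ and $\sigma_n$ are $3m-e-2m^2/e$ and $3m-e-(2m^2-1)/e$. They are concave in $e$, and by (2) both are maximal over the integers at $e=D$. This gives the formulas for $c$, $\sigma$ and $\theta$. It also gives $\kappa=(2m^2-D(D-1))/D$, so (2) bounds $\kappa$.

The inequalities $\beta\le\alpha\le2\beta$ say that $4m/3\le D\le3m/2$. For $m\ge7$ this follows from $|D-m\sqrt2|<1/2$. For $m=2,\dots,6$ it follows from $D=3,4,6,7,8$.

Finally, $\beta D=\alpha\beta+2\beta^2$ shows that $\beta>\sigma_n$. Hence $\sigma_{n+1}\ge(\alpha\beta+1+\beta)/(D+1)>\sigma_n$. ∎

For $1\le l\le m-1$, put $i(l)=\lfloor (l+1)/2\rfloor$ and $j(l)=\lceil (l+1)/2\rceil$. Both are at most $\alpha$, and $i(l)+j(l)=l+1$.

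**Lemma 2.** *Let $a_1,\dots,a_m$ be real numbers with $a_1\le\dots\le a_\alpha$. Put $\nu_l=a_{i(l)}+a_{j(l)}$. Then*
$$\sum_{k=\alpha+1}^m\ \sum_{l=1}^{m-1}(a_k-\nu_l)^+\ \ge\ \sum_{j=1}^m(2j-m-1-c)\,a_j .$$

*Proof.* On the right, the coefficient of $a_{\alpha+s}$ is $w_s=\kappa+2s-2$, and $0<w_s\le m-1$. For $j\le\alpha$, the coefficient of $a_j$ is $-u_j$, where $u_j=2(\alpha-j)+2-\kappa\ge0$. Since
$$\sum_l(a_{\alpha+s}-\nu_l)^+\ge w_sa_{\alpha+s}-\int_0^{w_s}\nu_{\lceil z\rceil}\,dz,$$
it suffices to prove the linear inequality
$$\sum_{s=1}^\beta\int_0^{w_s}\nu_{\lceil z\rceil}\,dz\le\sum_{j=1}^\alpha u_ja_j. \tag{3}$$

If all $a_j=1$, the two sides are $2\beta(\alpha-c)$ and $\alpha(\beta+c)$, which are equal. So it suffices to check (3) for the step sequences with $a_j=0$ for $j\le h$ and $a_j=1$ for $j>h$, where $1\le h<\alpha$.

For such a sequence, the $s$-th integral is $(w_s-2h+1)^++(w_s-2h)^+$. If $h>\beta$, all these integrals vanish and (3) holds. If $h\le\beta$, the right side of (3) minus the left side is
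$$\Psi(h)=(\alpha-h)(\alpha-h+1-\kappa)-(\beta-h)(2\beta-2h+2\kappa-1)-(\kappa-1)^+ .$$
This is concave in $h$, so we need only check the endpoints:
$$\Psi(1)=\min(\alpha-3c,\ \beta-2c),\qquad\Psi(\beta)=(\alpha-\beta)c-(\alpha-\beta-c)^+ .$$
From $c=\alpha\beta/(\alpha+2\beta)$ and $\beta\le\alpha\le2\beta$ we get $\alpha/4\le c\le\min(\alpha/3,\beta/2)$. Thus $\Psi(1)\ge0$. If $\alpha=\beta$, then $\Psi(\beta)=0$. Otherwise $(\alpha-\beta)c\ge c\ge\alpha-\beta-c$, because $2c\ge\alpha/2\ge\alpha-\beta$. ∎

## 3. Reduction to an invariant valuation

Let $v=\operatorname{ord}_E$ be a divisorial valuation of a function field over $\mathbb C$. For a nonzero rational form $\omega$ of top degree $d$, put $A_v(\omega)=1+\operatorname{ord}_E\omega$. A wedge of logarithmic differentials has at most a simple pole along $E$. Therefore
$$A_v(g\,df_1\wedge\dots\wedge df_d)\ge v(g)+\sum_i v(f_i). \tag{4}$$
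For a divisor $E$ over an affine space, the log discrepancy $A(v)$ is $A_v$ of the standard volume form. The log canonical threshold of an ideal is $\operatorname{lct}(\mathfrak a)=\min_vA(v)/v(\mathfrak a)$, and it can be computed on any log resolution.

The next lemma is an equivariant form of the standard tie-breaking and Kollár–Shokurov connectedness arguments; compare [KM, Theorem 5.48].

**Lemma 3.** *Let a finite group $G$ act linearly on $\mathbb C^N$. Let $\mathfrak a\ne0$ be a $G$-stable ideal generated by forms of degree $D$. If $\operatorname{lct}(\mathfrak a)<N/D$, then some $G$-invariant divisorial valuation $v$ over $\mathbb C^N$ satisfies $A(v)<(N/D)\,v(\mathfrak a)$.*

*Proof.* Let $g:Y\to\mathbb P=\mathbb P^{N-1}$ be a $G$-equivariant log resolution of the ideal sheaf defined by $\mathfrak a$, obtained by blowing up smooth $G$-stable centres. Write the pulled-back ideal as $\mathcal O_Y(-\Phi)$, with
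$$\Phi=\sum M_iE_i,\qquad K_{Y/\mathbb P}=\sum(A_i-1)E_i .$$
After blowing up the strata of $\sum E_i$ in order of increasing dimension, we may assume that distinct $E_i$ in the same $G$-orbit are disjoint.

The total space of $g^*\mathcal O(-1)$ is a log resolution of $(\mathbb C^N,\mathfrak a)$. Its zero section has log discrepancy $N$ and multiplicity $D$. The preimage of $E_i$ has log discrepancy $A_i$ and multiplicity $M_i$. Thus $\min A_i/M_i<N/D$, and it suffices to find a $G$-stable $E_i$ attaining this minimum.

Let $H$ be the pullback of the hyperplane class. Then $DH-\Phi$ is base point free. Choose a $G$-invariant effective $\mathbb Q$-divisor $B=\sum b_iE_i$ with $H-B$ ample. Ampleness is open, so we may assume that the ratios $b_i/M_i$, for $M_i>0$, differ on different orbits.

For small rational $\varepsilon>0$, the minimum
$$\lambda=\min_{M_i>0}\,(A_i-\varepsilon b_i)/M_i$$
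is then attained on exactly one orbit, and this orbit also minimizes $A_i/M_i$. We may further assume that $\lambda>0$, that $\lambda D+\varepsilon<N$, and that all $\varepsilon b_i<1$.

Let $S$ be the sum of the divisors in this orbit, and put $\Gamma=\lambda\Phi+\varepsilon B-K_{Y/\mathbb P}$. Then $\lfloor\Gamma\rfloor=S-Q$, where $Q$ is effective, exceptional, and has no component in common with $S$. The divisor
$$(Q-S)-(K_Y+\{\Gamma\})\sim_{\mathbb Q}\lambda(DH-\Phi)+\varepsilon(H-B)+(N-\lambda D-\varepsilon)H$$
is ample. Kawamata–Viehweg vanishing gives $H^1(Y,\mathcal O_Y(Q-S))=0$. Hence
$$\mathbb C=H^0(Y,\mathcal O_Y(Q))\longrightarrow H^0(S,\mathcal O_S(Q))$$
is surjective. Each connected component of $S$ contributes a nonzero section on the right, so $S$ is connected. Its irreducible components are disjoint, so there is only one. ∎

## 4. Proof of Theorem C

The ideal $\mathfrak a$ is nonzero. Indeed, take $r_i=z^i$, where $z$ has distinct coordinates. Since $m\le2\alpha$, one of the determinants (1) is then a Vandermonde determinant.

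Blowing up the origin gives $\operatorname{lct}(\mathfrak a)\le\theta$. By Lemma 3, it remains to prove
$$A(v)\ge\theta\,v(\mathfrak a)$$
for every $S_n$-invariant divisorial valuation $v$ over $V$. Fix such a $v$ and a uniformizer $t$. A bar denotes reduction modulo $t$.

Index coordinates by $0,\dots,m$. Write the generic point of $V$ as $r_i=(0,r_{i1},\dots,r_{im})\in\mathbb C(V)^n$, and put $\omega=\bigwedge dr_{ik}$.

### Step 1. Gaussian elimination

We choose vectors $u_0=1,u_1,\dots,u_m$ and construct an upper unitriangular matrix $(x_{jk})$ with rows $x_0=1,x_1,\dots,x_m$. The *candidates* at step $j$ are the vectors $r_i$ if $j\le\alpha$, and the products $r_ir_{i'}$ if $j>\alpha$.

For a candidate $u$, let $u^{(j)}$ be the unique vector in $u+\operatorname{span}(u_0,\dots,u_{j-1})$ that vanishes in coordinates $0,\dots,j-1$. For $k\ge j$, its $k$-th coordinate is
$$u^{(j)}_k=\frac{\det(u_0,\dots,u_{j-1},u)|_{\{0,\dots,j-1,k\}}}{\det(u_0,\dots,u_{j-1})|_{\{0,\dots,j-1\}}}.$$
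The group $S_n$ permutes the maximal minors of $(u_0,\dots,u_{j-1},u)$ transitively, up to sign. Here we use that the list contains $1$, and contains every $r_i$ whenever it contains a product. Since $v$ is invariant, *all these minors have the same valuation*. In particular, $v(u_k^{(j)})$ is independent of $k\ge j$.

Let $u_j$ be a candidate $u$ minimizing this valuation, let $a_j$ be the minimum, and put $x_j=u^{(j)}/u_j^{(j)}$ for this $u$. The minimum is finite because $\mathfrak a\neq0$. Renumber the $r_i$ so that $u_i=r_i$ for $i\le\alpha$. The construction has the following properties.

**(a)** The entries $x_{jk}$ are integral. For each $j$, all maximal minors of $(x_0,\dots,x_j)$ are units. Hence an element of $\overline V_j=\operatorname{span}(\bar x_0,\dots,\bar x_j)$ can be prescribed arbitrarily on any $j+1$ coordinates.

**(b)** We have $a_1\le\dots\le a_\alpha$ and $a_{\alpha+1}\le\dots\le a_m$. This follows from $u^{(j+1)}=u^{(j)}-u_j^{(j)}x_j$.

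**(c)** We have $v(\mathfrak a)\le v(\det(u_0,\dots,u_m))=\sum_j a_j$.

**(d)** We have $r_i=\sum_{j=1}^iT_{ij}x_j$, with $v(T_{ij})\ge a_j=v(T_{jj})$. For $k>\alpha$, the coefficient of $x_k$ in any product $r_ir_{i'}$ has valuation at least $a_k$.

By (d), the $r_i$ and the $t^{a_i}x_i$, for $1\le i\le\alpha$, span the same module over the valuation ring. Writing $x_ix_j=\sum_k\gamma_{ij}^kx_k$, we deduce
$$v(\gamma_{ij}^k)\ge a_k-a_i-a_j\qquad(1\le i,j\le\alpha<k). \tag{5}$$

### Step 2. A change of variables

Differentiating the relations in (d) row by row gives
$$\omega=\pm\prod_{j\le\alpha}T_{jj}^{\,m-j}\bigwedge_{1\le j\le i\le\alpha}dT_{ij}\ \wedge\bigwedge_{1\le l\le\alpha,\ k>l}dx_{lk}.$$

We now make the remaining entries $x_{lk}$ independent variables too. Adjoin indeterminates $y_{lk}$ for $\alpha<l<k\le m$, and extend $v$ by the Gauss valuation. This extension is divisorial, and $A_v(\omega\wedge dy)=A(v)$, where $dy=\bigwedge dy_{lk}$. For all $l>\alpha$ simultaneously, replace $x_l$ by
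$$x_l+\sum_{k>l}t^{a_k-a_l}y_{lk}x_k .$$

By (b), the matrix remains integral and unitriangular. The rows $x_0,\dots,x_\alpha$ are unchanged, and so is the module spanned by the $t^{a_k}x_k$ with $k>\alpha$. Hence (5) holds in the new basis, and (a) still holds for $j\le\alpha$. With the new entries,
$$t^{\sum_{\alpha<l<k}(a_k-a_l)}\,\omega\wedge dy=\pm\prod_{j\le\alpha}T_{jj}^{\,m-j}\bigwedge dT_{ij}\ \wedge\bigwedge_{1\le l<k\le m}dx_{lk}. \tag{6}$$

### Step 3. Independent equations

Fix $k>\alpha$, and let $1\le i,j\le\alpha$. Comparing $k$-th coordinates gives
$$\gamma_{ij}^k=x_{ik}x_{jk}-\sum_{1\le l<k}\gamma_{ij}^lx_{lk}.$$
Each $\gamma_{ij}^l$ is a polynomial in the entries of the columns numbered at most $l$. Put
$$g_{ij}=(x_i-x_{ik}\cdot1)(x_j-x_{jk}\cdot1).$$
Then, for $1\le l<k$,
$$\frac{\partial\gamma_{ij}^k}{\partial x_{lk}}=\delta_{il}x_{jk}+\delta_{jl}x_{ik}-\gamma_{ij}^l=-(\text{coefficient of }x_l\text{ in }g_{ij}).$$

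Suppose $a_i+a_j<a_k$. By (5) and (b), $\bar g_{ij}$ lies in $\overline V_{k-1}$. It also vanishes in coordinate $k$. A vector with these two properties is determined by its coefficients of $\bar x_1,\dots,\bar x_{k-1}$. So, for any set of such pairs $(i,j)$, the reduced gradients of the $\gamma_{ij}^k$ with respect to column $k$ have the same rank as the vectors $\bar g_{ij}$.

Define $\nu_l$ as in Lemma 2, and suppose $\nu_l<a_k$. We claim that the $\bar g_{ij}$ with $i\le i(l)$ and $j\le j(l)$ have rank at least $l$. The argument is Castelnuovo's classical one.

The span of these vectors contains every product $ff'$ in which $f\in\overline V_{i(l)}$ and $f'\in\overline V_{j(l)}$ both vanish in coordinate $k$. Choose $l$ coordinates different from $k$, and let $s$ be one of them. Split the other $l-1$ into sets of sizes $i(l)-1$ and $j(l)-1$. By (a), we can choose $f$ vanishing at $k$ and on the first set, and $f'$ vanishing at $k$ and on the second set, with both equal to $1$ at $s$. As $s$ varies, the products $ff'$ are linearly independent. This proves the claim.

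The sequence $\nu_l$ is nondecreasing. So for the indices $l$ with $\nu_l<a_k$ we can successively choose
$$f_{kl}\in\{\gamma_{ij}^k: i\le i(l),\ j\le j(l)\}$$
with linearly independent reduced gradients in column $k$. By (5), $v(f_{kl})\ge a_k-\nu_l$. Complete these functions, using entries of column $k$, to $k-1$ functions $f_{k1},\dots,f_{k,k-1}$ whose Jacobian with respect to that column is a unit. For $k\le\alpha$, simply put $f_{kl}=x_{lk}$.

The Jacobian matrix of all the $f_{kl}$ with respect to all the $x_{lk}$ is block triangular. Therefore
$$\bigwedge dx_{lk}=(\text{unit})\cdot\bigwedge df_{kl},\qquad\sum_{k,l} v(f_{kl})\ge\sum_{k>\alpha}\sum_{l=1}^{m-1}(a_k-\nu_l)^+ . \tag{7}$$

### Step 4. Conclusion

Substitute (7) into (6) and apply (4). The factors involving the $T_{ij}$ contribute at least
$$\sum_{j\le\alpha}\big((m-j)+(\alpha-j+1)\big)a_j .$$
Also $-\sum_{\alpha<l<k}(a_k-a_l)=\sum_{j>\alpha}(m+\alpha+1-2j)a_j$. Hence
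$$A(v)\ge\sum_{j=1}^m(m+\alpha+1-2j)a_j+\sum_{k>\alpha}\sum_l(a_k-\nu_l)^+ .$$
By Lemma 2 and (c), the right side is at least $(\alpha-c)\sum_ja_j\ge\theta\,v(\mathfrak a)$. This proves Theorem C. ∎

## 5. A uniform volume estimate

In §§5–6, $F$ is a finite extension of $\mathbb Q_p$, with ring of integers $\mathfrak o$, uniformizer $\pi$ and residue field of size $q$. Let $\mathcal O$ be the maximal order of an étale $F$-algebra of degree $n$. Let $\delta$ be the valuation of its discriminant over $\mathfrak o$.

Implied constants in these two sections depend only on $n$ and an upper bound for $[F:\mathbb Q_p]$. Note that $\delta$ is bounded in these terms.

Put $\Lambda=\mathcal O/\mathfrak o\cong\mathfrak o^m$, and give $\Lambda^\alpha$ volume $1$. For $r\in\Lambda^\alpha$, let $\ell(r)$ be the least valuation of the determinants (1), computed in an $\mathfrak o$-basis of $\mathcal O$. It is finite almost everywhere.

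**Proposition 4.** *For every integer $\ell\ge0$,*
$$\operatorname{vol}\{r:\ell(r)=\ell\}\ll(\ell+1)^Nq^{-\theta\ell+c\delta/2}.$$

*Proof.* We work on the quotient by $S_n$, so as to treat all étale algebras at once.

Give $V$ its natural structure over $\mathbb Z$, and let $\mathcal Q=\operatorname{Spec}\mathbb Z[V]^{S_n}$. The determinants (1) and the form $\omega$ are invariant up to sign. So the squares of the determinants generate an ideal $\mathfrak b$ on $\mathcal Q$, and $\omega^{\otimes2}$ descends to a rational bicanonical form $\xi$.

Fix a projective resolution $h:Y\to\mathcal Q_{\mathbb Q}$ with a simple normal crossings divisor $\sum E_i$ such that
$$\mathfrak b\,\mathcal O_Y=\mathcal O_Y\Big(-\sum2M_iE_i\Big),\qquad\operatorname{div}\xi=\sum2(A_i-1)E_i,\qquad M_i,A_i\in\tfrac12\mathbb Z .$$
Extend the valuation of a geometric component of $E_i$ to $\mathbb C(V)$, with ramification index $e$. We obtain a divisorial valuation $v$ over $V$ with $v(\mathfrak a)=eM_i$. The Hurwitz formula gives $A(v)=eA_i$. Thus $A_i>0$, so $A_i\ge1/2$, and Theorem C gives $A_i\ge\theta M_i$.

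Let $\mu=|\xi|^{1/2}$ be the induced measure on the compact set $\Omega=h^{-1}(\mathcal Q(\mathfrak o))\subset Y(F)$. We claim that
$$\mu\{y\in\Omega:\operatorname{ord}\mathfrak b(y)=2u\}\ll(u+1)^Nq^{-\theta u}. \tag{8}$$
This is the usual computation of Igusa and Denef [De, §§2–3], which we recall.

For $p$ outside a finite set depending only on $n$, the resolution data have good reduction. Then $\Omega$ is the union of the residue discs of the points of $Y(\mathbb F_q)$. For each set $I$ of indices, $O(q^{N-|I|})$ of these points lie on exactly the divisors $E_i$ with $i\in I$. The disc of such a point has coordinates $z\in(\pi\mathfrak o)^N$ in which
$$\operatorname{ord}\mathfrak b=2\sum_{i\in I}M_i\operatorname{ord}z_i,\qquad d\mu=\prod_{i\in I}|z_i|^{A_i-1}|dz|.$$

The subset where $\operatorname{ord}z_i=k_i$ for all $i\in I$ has measure at most $q^{-(N-|I|)-\sum A_ik_i}$. Summation over the $k_i$ with $M_i=0$ contributes a bounded factor. The remaining $k_i$ satisfy $\sum M_ik_i=u$. They have $O((u+1)^N)$ possibilities, each with $\sum A_ik_i\ge\theta u$. This proves (8) for these $p$.

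Only finitely many fields $F$ remain. For each of them, cover $\Omega$ by finitely many charts in which the same monomial formulas hold up to constants. The same estimate follows.

Now the $n$ homomorphisms $\mathcal O\to\overline F$ identify $\Lambda^\alpha\otimes\overline F$ with $V_{\overline F}$, canonically up to $S_n$. Hence the composite map to $\mathcal Q$ is defined over $F$. It is generically étale, has fibres of size at most $n!$, and sends $\Lambda^\alpha$ into $\mathcal Q(\mathfrak o)$.

The square of the determinant of the embedding matrix is the discriminant. So $\operatorname{ord}\mathfrak b$ pulls back to $2\ell(r)+\delta$, and $\mu$ pulls back to $q^{-\alpha\delta/2}|dr|$. Discarding sets of measure zero and applying (8), we get
$$q^{-\alpha\delta/2}\operatorname{vol}\{\ell(r)=\ell\}\ll(\ell+1)^Nq^{-\theta(\ell+\delta/2)}.$$
Since $\alpha-\theta=c$, this is the assertion. ∎

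## 6. Counting local orders

Call an $\mathfrak o$-order $R\subset\mathcal O$ *basic* if $R\subset\mathfrak o+\pi\mathcal O$. Call it *standard* if
$$\mathfrak o+\pi^2\mathcal O\subset R\subset\mathfrak o+\pi\mathcal O\qquad\text{and}\qquad[\mathcal O:R]=q^D .$$
Every lattice satisfying these conditions is an order. So the number of standard orders is
$$\binom m\beta_q=q^{\alpha\beta}+O(q^{\alpha\beta-1}). \tag{9}$$

**Proposition 5.**

1. *The number of orders of index $q^e$ is $\ll(e+1)^Nq^{c(e+\delta/2)}$.*
2. *If $\delta=0$ and $e\le D$, the number of basic nonstandard orders of index $q^e$ is $\ll q^{\sigma e-1-1/D}$.*

*Proof.* Fix a decomposition $\Lambda=\Lambda'\oplus W$ with ranks $\alpha$ and $\beta$, and let $\operatorname{pr}$ be the projection to $\Lambda'$. For an order $R$ of index $q^e$, put $R'=R/\mathfrak o$ and
$$U(R)=\{r\in(R')^\alpha:\ \operatorname{pr}r_1,\dots,\operatorname{pr}r_\alpha\text{ is a basis of }\operatorname{pr}R'\}.$$
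Then $\operatorname{vol}U(R)=q^{-\alpha e}\prod_{i=1}^\alpha(1-q^{-i})\ge q^{-\alpha e}/4$.

Let $r\in U(R)$ with $\ell(r)$ finite. Let $L\subset\Lambda$ be the span of the $r_i$. Let $M\subset\Lambda$ be the span of the $r_i$ and the pairwise products of their lifts. Both modules depend only on $r$, and $L\subset M\subset R'$. The definition of $U(R)$ gives
$$R'=L\oplus(R'\cap W),\qquad M=L\oplus(M\cap W).$$
Thus $M/L$ is free of rank $\beta$. By Nakayama's lemma, some $\beta$ of the products form a basis of it. It follows that $[\Lambda:M]=q^{\ell(r)}$, and in particular $\ell(r)\ge e$.

Given $r$, the order $R$ is determined by $R'\cap W$. This lattice contains $M\cap W$ with index $q^{\ell(r)-e}$. A lattice of rank $\beta$ has $\binom{\beta+g-1}{g}_q\le4q^{(\beta-1)g}$ overlattices of index $q^g$. So $r$ belongs to $U(R)$ for at most $4q^{(\beta-1)(\ell(r)-e)}$ orders $R$ of index $q^e$.

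Now let $\mathcal R$ be any set of orders of index $q^e$. Suppose that $\ell(r)\ge\ell_0\ge e$ on $U(R)$ for every $R\in\mathcal R$. Double counting and Proposition 4 give
$$
\begin{aligned}
\#\mathcal R&\ll q^{\alpha e}\sum_{\ell\ge\ell_0}q^{(\beta-1)(\ell-e)}(\ell+1)^Nq^{-\theta\ell+c\delta/2}\\
&=q^{c(e+\delta/2)}\sum_{\ell\ge\ell_0}(\ell+1)^Nq^{-\kappa(\ell-e)}\\
&\ll(\ell_0+1)^Nq^{c(e+\delta/2)-\kappa(\ell_0-e)}.
\end{aligned}
$$
Taking $\ell_0=e$ proves part 1.

For part 2, let $R$ be basic and $r\in U(R)$. Then $r=\pi r'$ with $r'\in\Lambda^\alpha$, so $\ell(r)=D+\ell(r')\ge D$.

If $e<D$, take $\ell_0=D$. Since $\kappa\ge2/D$, the resulting exponent is at most
$$ce-2(D-e)/D=\sigma e-1-(D-e)/D\le\sigma e-1-1/D .$$

If $e=D$ and $\ell(r')=0$, then the $r_i'$ and their products span $\Lambda$. Hence $\pi^2\Lambda\subset R'$, and $R$ is standard. So for nonstandard $R$ we may take $\ell_0=D+1$. This gives the exponent $cD-\kappa\le\sigma D-1-2/D$. ∎

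**Corollary 6.** *If $\delta=0$, the number of basic orders of index $q^e$ is $\ll(e+1)^Nq^{\sigma_ne-1}$.*

*Proof.* For $e<D$, use part 2. For $e\ge D$, use part 1 and $ce\le\sigma e-1$. ∎

**Proof of Theorem B.** Part 1 of Proposition 5 shows that the local abscissa is at most $c$. Multiplying that estimate over the primes dividing $k$, and using the divisor bound, gives the bound for $f_K(k)$.

For the converse we use Brakenhoff's orders. Consider the lattices $R$ with
$$\mathbb Z_p+p^{2j}\mathcal O\subset R\subset\mathbb Z_p+p^j\mathcal O,\qquad(\mathbb Z_p+p^j\mathcal O)/R\cong(\mathbb Z/p^j)^\beta .$$
They are orders of index $p^{jD}$, and there are at least $p^{j\alpha\beta}=p^{cjD}$ of them. So $Z_{K,p}(s)$ diverges at $s=c$. ∎

## 7. Proof of Theorem A

Let $n\ge6$. Implied constants may now depend on $K$. Put
$$\rho=\sigma-\frac1{D(D+1)}=c+\frac1{D+1}.$$
Let $f^*(p^e)$ be the number of nonstandard orders of index $p^e$ in $\mathcal O=\mathcal O_K\otimes\mathbb Z_p$.

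**Proposition 7.** *We have $f^*(p^e)\ll(e+1)^Np^{\rho e-1}$ for all $e\ge1$ if $n\ge7$, and for all $e\ge2$ if $n=6$.*

*Proof.* Proposition 5(1) handles the finitely many ramified primes. It also handles $e>D$, since then $ce\le\rho e-1$. So let $p$ be unramified and $e\le D$. Basic orders are covered by Proposition 5(2), because $(\sigma-\rho)e\le1/D$.

Suppose $R$ is not basic. Its image in $\mathcal O/p\mathcal O$ is an étale subalgebra different from $\mathbb F_p$. The Teichmüller lifts $\lim_j x^{p^{j!}}$ of the elements $x\in R$ lie in $R$. They generate an étale $\mathbb Z_p$-subalgebra $S\neq\mathbb Z_p$ with
$$S\subset R\subset S+p\mathcal O .$$
There are $O(1)$ possibilities for $S$.

Write $S=\prod S_i$, where $S_i$ is the ring of integers of an unramified extension of degree $d_i$. Correspondingly $\mathcal O=\prod\mathcal O_i$ and $R=\prod R_i$. Here $\mathcal O_i$ is étale of some rank $n_i<n$ over $S_i$, and $R_i$ is a basic $S_i$-order in $\mathcal O_i$.

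Factors with $n_i=1$ are trivial. Every other factor has index $p^{d_ie_i}$ with $e_i\ge1$, and $\sum d_ie_i=e$. If $n_i=2$, there is exactly one order of this index. If $n_i\ge3$, Corollary 6 gives $O(p^{d_i(\sigma_{n_i}e_i-1)})$ choices.

Let $n\ge7$. Then $\sigma_{n-1}\ge\sigma_6=1$, and at least one factor is nontrivial. So there are $O(p^{\sigma_{n-1}e-1})$ nonbasic orders. The numbers $\sigma_{n-1}<\sigma_n$ have denominators at most $D$. Hence $\sigma_{n-1}\le\sigma_n-1/D^2<\rho$, as required.

Let $n=6$, so that $\rho=55/56$ and $2\le e\le7$. If there is exactly one nontrivial factor, and it has $d_i=1$ and $n_i\ge3$, the count is $O(p^{5e/6-1})$. In every other case it is $O(p^{e-2})$. Both bounds suffice. ∎

**The case $n\ge7$.** By (9) and Proposition 7,
$$Z_{K,p}(s)=1+p^{\alpha\beta-Ds}+E_p(s),$$
where the Dirichlet series $\sum_pE_p(s)$ converges absolutely for $\operatorname{Re}s>\rho$. In that half-plane $|p^{\alpha\beta-Ds}|<p^{-D/(D+1)}$, so these terms are square summable. Therefore
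$$Z_K(s)=\zeta(Ds-\alpha\beta)H(s),\qquad H(s)=\prod_p(1-p^{\alpha\beta-Ds})Z_{K,p}(s)=\sum_kh(k)k^{-s},$$
where $H$ converges absolutely for $\operatorname{Re}s>\rho$. Each Euler factor of $H$ is positive at $\sigma$, so $H(\sigma)>0$. Finally,
$$
\begin{aligned}
\mathcal N_K(X)&=\sum_{k\le X}h(k)\sum_{j^D\le X/k}j^{\alpha\beta}
=\sum_{k\le X}h(k)\left(\frac{(X/k)^\sigma}{\alpha\beta+1}+O\big((X/k)^c\big)\right)\\
&=\frac{H(\sigma)}{\alpha\beta+1}X^\sigma+O(X^{\rho+\varepsilon}).
\end{aligned}
$$

**The case $n=6$.** Let $K_2$ be the étale algebra attached to the Galois set of two-element subsets of $\operatorname{Hom}(K,\overline{\mathbb Q})$. It is a product of $r_2$ fields.

For unramified $p$, orders of index $p$ correspond to subalgebras of codimension one in $\mathcal O/p\mathcal O$. These correspond to Frobenius-stable two-element subsets. So $f_K(p)$ is the $p$-th coefficient of the Dedekind zeta function $\zeta_{K_2}$. As before, (9) and Proposition 7 give
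$$Z_K(s)=\zeta_{K_2}(s)\,\zeta(7s-6)\,H(s),$$
with $H$ absolutely convergent for $\operatorname{Re}s>55/56$ and $H(1)>0$.

Thus $Z_K$ has nonnegative coefficients and continues meromorphically to this half-plane, with polynomial growth in vertical strips. Its only pole there is at $s=1$, and has order $r_2+1$. Under these hypotheses, the standard Tauberian theorem [CT, Appendix A] gives $\mathcal N_K(X)=XP_K(\log X)+O(X^{1-\eta})$ with $\deg P_K=r_2$. This proves Theorem A. ∎

The proof also shows that Brakenhoff's construction accounts for almost all orders, apart from their behaviour at small primes.

**Corollary 8.** *Let $n\ge7$. Among the orders of index at most $X$, the proportion that are maximal or standard at every prime $p>B$ is $1-O_K(B^{-1/(D(D+1))})$.*

*Proof.* By Proposition 7 and Theorem A, the number of other orders is at most
$$\sum_{p>B}\sum_{e\ge1}f^*(p^e)\,\mathcal N_K(X/p^e)\ll X^\sigma\sum_{p>B}p^{-1-(\sigma-\rho)}\ll X^\sigma B^{-(\sigma-\rho)}.\qquad∎$$
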